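\documentclass[12pt]{article}

\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}

\def \le {\leqslant}
\def \ge {\geqslant}

\begin{document}

\begin{Large}
\centerline{\bf Small fractional parts of polynomials}
\centerline{\bf and small powers of the logarithm}
\end{Large}
\vskip+1.5cm
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\bf Abstract.}\,\,
We show that for every $\varepsilon>0$, every real polynomial $f$ of degree at least $d_0(\varepsilon)$ and every sequence of reals $\eta_n$ the set
$$
\{ \alpha \in \mathbb{R}:\,\,\, \liminf_{n\to \infty}\,\, n(\log n)^{\varepsilon} \, \|\alpha f(n)-\eta_n\|\,>0\}
$$
has Hausdorff dimension one. As usual, $\|\cdot\|$ is the distance to $\mathbb{Z}$. The proof combines an iteration of the Peres--Schlag construction with the determinant method.
\vskip+1.5cm

{\bf 1.\,\, Introduction.} Our main result is as follows.

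{\bf Theorem 1.}\,\,{\it Let $f\in\mathbb{R}[x]$ have degree $d$, and let $s$ be a positive integer. Suppose that one of the following conditions holds:

{\rm (A)} $s=1$ and $d\ge 2$;

{\rm (B)} $s\ge 2$, $f\in\mathbb{Q}[x]$ and $d\ge 8^s/6$;

{\rm (C)} $s\ge 2$ and $d\ge 2^{7s+3}$.

\noindent Then for every sequence of reals $\eta_n$ the set
\begin{equation}
\{ \alpha \in \mathbb{R}:\,\,\, \liminf_{n\to \infty}\,\, n(\log n)^{\frac1{s+1}} \, \|\alpha f(n)-\eta_n\|\,>0\}
\label{SET}
\end{equation}
meets every interval in a set of Hausdorff dimension $1$.}

For example, for polynomials with integer coefficients we obtain the factor $n(\log n)^{1/3}$ when $d\ge 11$ and $n(\log n)^{1/4}$ when $d\ge 86$. Taking $s=\lceil 1/\varepsilon\rceil-1$ we get the following

{\bf Corollary.}\,\,{\it Let $0<\varepsilon<1/2$ and let $f$ be a real polynomial of degree $d\ge 2^{7/\varepsilon+3}$. Then for every sequence of reals $\eta_n$ the set
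$$
\{ \alpha \in \mathbb{R}:\,\,\, \liminf_{n\to \infty}\,\, n(\log n)^{\varepsilon} \, \|\alpha f(n)-\eta_n\|\,>0\}
$$
has Hausdorff dimension $1$. For $f\in\mathbb{Q}[x]$ it suffices that $d\ge 8^{1/\varepsilon}$.}

The problem goes back to W. Schmidt \cite{S}. Using the method of Y. Peres and W. Schlag \cite{P}, N. Moshchevitin \cite{M} proved that the numbers $\alpha$ with $\liminf n\log n\,\|\alpha f(n)\|>0$ form a set of dimension at least $d/(d+1)$. Y. Bugeaud and N. Moshchevitin \cite[Theorem 7]{BM} showed that the dimension is $1$, and noted that the method admits shifts. The survey \cite[Section 1.5]{M2} records $n\log n$ as the best known factor for squares and predicts that it is not optimal. We know of no published improvement in any degree $d\ge2$. In Theorem 1 the exponent $1$ of the logarithm is replaced by $O(1/\log d)$. Case (A) is just the first step of our iteration. The main content lies in (B) and (C), where the exponent is below $1/2$.

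By a theorem of Cassels \cite{C}, $\liminf n\log n\,\|\alpha n^d\|=0$ for almost all $\alpha$. So for $f(n)=n^d$ and $\eta_n=0$ the set (\ref{SET}) is a null set. For results in the opposite direction, valid for all $\alpha$, see \cite{B} and A. Zaharescu's paper \cite{Z}.

We expect that the logarithm can be removed altogether, but we do not prove this for any $d\ge 2$. The remark after Lemma 4 shows that the order $1/\log d$ is the limit of our method. Also, the results of \cite{M,BM} cover general sequences of polynomial growth, while we treat polynomials only.

Let us describe the proof. To show that the intervals forbidden by $n\asymp N$ remove a small part of the surviving set, the argument of \cite{M} goes back about $\log N$ dyadic scales. We go back only $(\log N)^{1/(s+1)}$ scales, which creates an error term. We square this term, go back $(\log N)^{2/(s+1)}$ scales, and repeat. After $s$ steps it remains to count relations $h_1f(n_1)+\dots+h_kf(n_k)\approx 0$ with $k\le 2^s$ and $|h_j|\le N$. Moment estimates for a surviving set are familiar from R. Hough's work on covering systems \cite{H}. For the counting we use a version of the determinant method of E. Bombieri and J. Pila \cite{BP} and D.\,R. Heath-Brown \cite{HB}. This method was applied to diagonal equations of large degree by P. Salberger and T. Wooley \cite{SW}, and to higher correlations of $\alpha n^d$ by C. Lutsko, N. Rome and N. Technau \cite{LRT}. There the equations are treated one at a time. Here the coefficients $h_j$ have to be among the unknowns (Lemma 3).

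\vskip+0.5cm
{\bf 2.\,\, Parameters.}

Multiplying $f$ by a nonzero constant only rescales $\alpha$. So we assume that the leading coefficient $a$ of $f$ is positive, and that $f\in\mathbb{Z}[x]$ in case (B). Put
$$
\theta=\frac1{s+1},\qquad K=2^s,\qquad N=2^m,\qquad \mathcal{N}=\{N,N+1,\dots,2N-1\},
$$
where $m$ is always large. Implied constants may depend on $f$, $s$ and other fixed parameters, but not on $N$ or on the shifts. Let
$$
\varphi(z)=\frac{f(Nz)}{aN^d}.
$$
The coefficients of $\varphi(z)-z^d$ are $O(1/N)$.

For $0\le i\le s$ define
$$
T_i=1/2\ \text{ in cases (A), (B)},\qquad T_i=N^{(s-i)K}\ \text{ in case (C)}.
$$
For $1\le i\le s$, $k=2^i$ and $L\ge1$, let $V_i(N,L)$ be the number of pairs $({\bf n},{\bf h})\in\mathcal{N}^k\times\mathbb{Z}^k$ such that
\begin{equation}
\max_j|h_j|\le N,\qquad \Big|\sum_{j=1}^k h_jf(n_j)\Big|\le T_i
\label{V1}
\end{equation}
and
\begin{equation}
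T_{i-1}<\Big|\sum_{j=1}^{k/2} h_jf(n_j)\Big|\le \frac{N^{d+1}}{L}.
\label{V2}
\end{equation}

If $s\ge2$ and $\rho,r$ are positive integers with $\rho+r\le K$, then
\begin{equation}
\frac{\rho\, r(r+3)}2<\frac{K^3}6,\qquad \frac{\rho\,(r+1)(r+4)}2<\frac{K^3}3.
\label{RHO}
\end{equation}
Indeed, for $K=4$ the left-hand sides are at most $10$ and $18$. For $K\ge8$ use $\rho r^2\le 4K^3/27$ and $\rho r\le K^2/4$.

Fix an even nonnegative Schwartz function $\chi$ such that $\chi\ge1$ on $[-1,1]$ and $\widehat\chi$ is supported in $[-1,1]$. Put $\chi_\lambda(x)=\lambda\chi(\lambda x)$. Fix $c_1=c_1(f)$ such that $1+f(n)/N^d\le c_1$ for $n\in\mathcal{N}$, and define
\begin{equation}
c=\frac{1}{400\,c_1(\widehat\chi(0)+1)},\qquad \delta_m=\frac{c}{m^{\theta}},\qquad l_m=\left\lceil\log_2\frac{2^{(d+1)m}}{\delta_m}\right\rceil .
\label{PARA}
\end{equation}

\vskip+0.5cm
{\bf 3.\,\, Sets.}

Fix a closed dyadic interval $J$ of length at most $1$ and a number $\gamma\in(0,1)$. Let $m_0$ be large in terms of $f,s,J,\gamma$. Let $\mathcal{U}$ be any countable family of open intervals such that
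\begin{equation}
|U|<2^{-l_{m_0}}\ \ (U\in\mathcal{U}),\qquad \sum_{U\in\mathcal{U}}|U|^\gamma\le1.
\label{U}
\end{equation}
We remove these intervals together with the forbidden ones. This device will give the bound for the dimension.

A {\it cell of rank $m$} is a closed dyadic interval of length $2^{-l_m}$. For $m>m_0$ put
$$
E_m=\{x:\ \|xf(n)-\eta_n\|<\delta_m/N\ \text{ for some } n\in\mathcal{N}\}.
$$
Let $A_m$ be the union of the cells of rank $m$ which meet $E_m$. Let $A_m'$ be the union of the cells of rank $m$ which meet some $U\in\mathcal{U}$ with $2^{-l_m}\le|U|<2^{-l_{m-1}}$. Put $B_m=J$ for $m\le m_0$. For $m>m_0$ let $B_m$ be the union of those cells of rank $m$ in $B_{m-1}$ which are not cells of $A_m$ or $A'_m$. The sets $B_m$ are compact and nested. With $\mu$ denoting Lebesgue measure,
\begin{equation}
\mu(B_m)\ge\mu(B_{m-1})-\mu(A_m\cap B_{m-1})-\mu(A_m').
\label{STEP}
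\end{equation}
By (\ref{U}),
\begin{equation}
\mu(A'_m)\le 3\cdot 2^{-(1-\gamma)l_{m-1}}.
\label{APRIME}
\end{equation}
By (\ref{PARA}), the function
$$
\Phi(x)=\#\{n\in\mathcal{N}:\ \|xf(n)-\eta_n\|\le c_1\delta_m/N\}
$$
is at least $1$ on $A_m$.

If $B$ is a finite union of intervals of length $1/\lambda$, then ${\bf 1}_B\le {\bf 1}_B*\chi_\lambda$. Hence for every bounded measurable $F\ge0$
\begin{equation}
\int_B F\le\int_B F*\chi_\lambda .
\label{SMOOTH}
\end{equation}

\vskip+0.5cm
{\bf 4.\,\, Lemmata.}

{\bf Lemma 1.}\,\,{\it Let $1\le T\le N^{d-2}$, and let $u,u'$ be positive integers such that $u/u'$ is not the $d$-th power of a rational number. Then the inequality
$$
|uf(n)-u'f(n')|\le T
$$
has $O(T^{1/d})$ solutions $(n,n')\in\mathcal{N}^2$, uniformly in $u,u'$.}

Proof. If there is a solution, then $\lambda=(u/u')^{1/d}\asymp1$. We have $(f(x)/a)^{1/d}=x+b+O(1/x)$ with a constant $b$. So every solution satisfies
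$$
|n'+b-\lambda(n+b)|\ll N^{-1}+TN^{1-d}\ll N^{-1}.
$$
Thus the solutions lie in a parallelogram of area $O(1)$. Cut it into $O(1)$ convex pieces of area less than $1/2$. The integer points of each piece are collinear, so they have the form $(n_0+py,\,n_0'+p'y)$, $y\in\mathbb{Z}$, with $(p,p')\in\mathbb{Z}^2\setminus\{0\}$. In the polynomial $uf(n_0+py)-u'f(n_0'+p'y)$ the coefficient of $y^d$ is $a(up^d-u'p'^d)$, which is at least $a$ in absolute value. So $y$ lies within $(T/a)^{1/d}$ of one of its $d$ roots. Lemma 1 follows.

{\bf Lemma 2.}\,\,{\it Let $k\ge3$ be fixed. Let $h_1,\dots,h_k$ be integers with $|h_j|\le N^{1/4}$ and $h_1h_2h_3\ne0$. Then the inequality
$$
|h_1f(n_1)+\dots+h_kf(n_k)|\le N^{d-4}
$$
has $O(N^{k-4/3})$ solutions in $\mathcal{N}^k$.}

Proof. Put $z_j=n_j/N$ and $\zeta=-\sum_{j\ge3}h_j\varphi(z_j)$. Every solution satisfies
$$
h_1\varphi(z_1)+h_2\varphi(z_2)=\zeta+O(N^{-4}),
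$$
and $n_2$ is determined by the other variables. For given $n_4,\dots,n_k$ there are $O(N^{2/3})$ values of $n_3$ with $|\zeta|\le N^{-1/3}$. This gives $O(N^{k-4/3})$ solutions.

Now fix $n_3,\dots,n_k$ with $|\zeta|>N^{-1/3}$. The conditions
$$
h_1\varphi(z)+h_2\varphi(\psi)=\zeta,\qquad 1/2\le\psi\le3
$$
define a function $\psi(z)$ on a subinterval of $[1,2]$, and every solution has $z_2=\psi(z_1)+O(N^{-4})$. Differentiating twice we find
$$
\psi''=-\frac{h_1\varphi''(z)\varphi''(\psi)}{h_2^2\,\varphi'(\psi)^3}
\left(h_1\frac{\varphi'(z)^2}{\varphi''(z)}+h_2\frac{\varphi'(\psi)^2}{\varphi''(\psi)}\right).
$$
Since $\varphi'^2/\varphi''=\frac d{d-1}\varphi+O(1/N)$, the bracket equals $\frac d{d-1}\zeta+O(N^{-3/4})$. Hence $\psi''$ has constant sign and $|\psi''|\gg N^{-5/6}$. The second divided difference of $z_2$ with respect to $z_1$ at any three solutions is $\frac12\psi''(z^*)+O(N^{-2})$ for some $z^*$, so it has this same sign. Therefore the points $(n_1,n_2)$ are in strictly convex position. By Jarn\'{\i}k's theorem \cite{J}, a convex lattice polygon in a square of side $N$ has $O(N^{2/3})$ vertices. Summation over $n_3,\dots,n_k$ proves Lemma 2.

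The next lemma bounds the number of values $f(n)$ in a generalized arithmetic progression. We use B\'ezout's theorem and the following bound of M. Chardin \cite{Ch}: on an irreducible complex affine variety of dimension $e$ and degree $\Delta$, the polynomials of degree at most $u$ span a space of functions of dimension at most $\Delta\binom{u+e}{e}$.

{\bf Lemma 3.}\,\,{\it Fix $\varepsilon>0$ and integers $r\ge1$, $2\le D_1\le d$, $D_2\ge1$. Put $w=D_1(D_2+1)-1$. Let $H\ge1$ and let $\ell$ be a real linear form in $r$ variables. Let $\mathcal{A}\subset\mathcal{N}$, and suppose that for every $n\in\mathcal{A}$ there are integers $h_0\ne0,h_1,\dots,h_r$ of absolute value at most $H$ with
\begin{equation}
\left|\varphi\left(\frac nN\right)-\ell\left(\frac{h_1}{h_0},\dots,\frac{h_r}{h_0}\right)\right|\le N^{-w}.
\label{GAP}
\end{equation}
Then, uniformly in $H$ and $\ell$,
$$
\#\mathcal{A}\ll \left(N^{1/D_2}H^{1/D_1}\right)^{q+\varepsilon},\qquad q=\frac{(r+1)(r+4)}2.
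$$
If the left-hand side of (\ref{GAP}) is zero for every $n\in\mathcal{A}$, the same bound holds with $q=r(r+3)/2$.}

Proof. Put $Z=N^{1/D_2}H^{1/D_1}$. As $w\ge D_1D_2$, we have $N^{D_1}H^{D_2}\le Z^w$. For each $n\in\mathcal{A}$ fix the integers $h_j$ and {\it mark} the point
$$
x=(z,v)=\left(\frac nN,\frac{h_1}{h_0},\dots,\frac{h_r}{h_0}\right)\in\mathbb{C}^{r+1}.
$$
We write $h_0(x)$ for its $h_0$. We prove by induction on $e$ that an irreducible variety $Y\subset\mathbb{C}^{r+1}$ of dimension $e$ and degree at most $\Delta$ contains
\begin{equation}
O_\Delta\left(Z^{e(e+3)/2+3e\varepsilon}\right)
\label{IND}
\end{equation}
marked points. Since $\varepsilon$ is arbitrary, the lemma follows by taking $Y=\mathbb{C}^{r+1}$ or, for the last assertion, the components of the hypersurface $\varphi(z)=\ell(v)$. The case $e=0$ is trivial, so let $e\ge1$. All constants below may depend on $\Delta$, but not otherwise on $Y$.

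{\it Step 1: blocks.} Let $W_u$ be the space of functions on $Y$ given by complex polynomials of degree at most $u(D_1-1)$ in $z$ and of total degree at most $uD_2$ in $v$. Put $R_u=\dim W_u$ and $\Sigma_u=R_0+\dots+R_{u-1}$. By Chardin's bound, $\Sigma_u\ll u^{e+1}$. Therefore there is a positive integer $t=O(1)$ with
\begin{equation}
tR_t\le(e+1+\varepsilon)\Sigma_t.
\label{HILB}
\end{equation}
Indeed, as long as (\ref{HILB}) fails we have $\Sigma_{t+1}>(1+(e+1+\varepsilon)/t)\Sigma_t$, and this forces $\Sigma_t\gg t^{e+1+\varepsilon}$. Write $R=R_t$. Note that $2\le R\ll1$.

Call a subset of $Y$ {\it full} if no nonzero element of $W_t$ vanishes on it. Order the marked points of $Y$ by the coordinate $z$, and cut this list into consecutive {\it blocks}, closing each block as soon as it becomes full. A remainder which is not full may be left. By B\'ezout's theorem, a set which is not full lies on $O(1)$ irreducible varieties of dimension $e-1$ and degree $O(1)$. This applies to the remainder and to each block without its last point. So by the induction hypothesis it is enough to show that there are $O(Z^{e+1+3\varepsilon})$ blocks.

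We measure lengths of blocks and distances between them in the coordinate $z$. Every block has length between $1/N$ and $1$. Put
$$
M=Z^{e+1+2\varepsilon}.
$$
As $\log N\ll Z^\varepsilon$, it is enough to show that for each $\delta\in[1/N,1]$ there are $O(M)$ blocks with length in $(\delta/2,\delta]$. Suppose that there are more than $(R+1)(2M+2)$ of them. The blocks occupy disjoint intervals, so we can select $R+1$ of these blocks at mutual distances at least $M\delta$. From each selected block we keep a full subset of $R$ points. We shall reach a contradiction for large $N$.

{\it Step 2: two norms.} For $P\in W_t$ and a set $X$ of marked points of $Y$ put
$$
\widetilde P(x)=h_0(x)^{tD_2}P(x),\qquad \|P\|_X^2=\sum_{x\in X}|\widetilde P(x)|^2.
$$
Fix a basis $P_1,\dots,P_R$ of $W_t$. Among the points kept, choose $x_1,\dots,x_R$ so that $|\det(\widetilde P_i(x_j))|$ is maximal. This maximum is positive. By Cramer's rule, $|\widetilde P(x)|\le\sum_j|\widetilde P(x_j)|$ for every $P\in W_t$ and every point $x$ kept. One of our $R+1$ full sets contains none of the $x_j$. Call it $X$, and let $X'$ be the union of the others. Then $\|\cdot\|_X$ and $\|\cdot\|_{X'}$ are Hermitian norms on $W_t$, and
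\begin{equation}
\|P\|_X\ll\|P\|_{X'}\qquad(P\in W_t).
\label{DOM}
\end{equation}

{\it Step 3: an auxiliary function.} Let $z_0$ be the first coordinate of a point of $X$. Real polynomials $g(z,y)$ with $\deg_zg<D_1$ and $\deg_yg\le D_2$ have $w+1$ coefficients. So there is such a polynomial, with coefficient vector of length $1$, for which $(z-z_0)^w$ divides $g(z,\varphi(z))$. We claim that
\begin{equation}
|g(z,\varphi(z))|\asymp|z-z_0|^w\qquad(1\le z\le2).
\label{ORD}
\end{equation}
The upper bound is clear. If the lower bound failed along a sequence $N\to\infty$, then by compactness we would get a polynomial $g\neq0$ of the same shape such that $g(z,z^d)$ has $w+1$ zeros in $[1,2]$, counted with multiplicity. But $g(z,z^d)$ is nonzero, because $D_1\le d$, and it has at most $w+1$ monomials. This contradicts Descartes' rule of signs.

Put $G(z,v)=g(z,\ell(v))\in W_1$. By (\ref{GAP}), $G=g(z,\varphi(z))+O(N^{-w})$ at the marked points. Since $\delta\ge1/N$ and $M$ is large, (\ref{ORD}) gives
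$$
|G|\ll\delta^w\ \text{ on } X,\qquad |G|\gg(M\delta)^w\ \text{ on } X'.
$$
Together with (\ref{DOM}) this yields, for $0\le b\le t$ and $P\in W_{t-b}$,
\begin{equation}
\|G^bP\|_X\ll\delta^{wb}\|P\|_{X'}\ll M^{-wb}\|G^bP\|_{X'}.
\label{FLAG}
\end{equation}

{\it Step 4: determinants.} For a basis of $W_t$, let $\Gamma$ and $\Gamma'$ be its Gram determinants with respect to $\|\cdot\|_X$ and $\|\cdot\|_{X'}$. The ratio $\Gamma/\Gamma'$ does not depend on the basis. Consider the flag
$$
W_t\supset GW_{t-1}\supset\dots\supset G^tW_0.
$$
As $Y$ is irreducible and $G\ne0$ on $Y$, we have $\dim G^bW_{t-b}=R_{t-b}$. Take a basis adapted to this flag and orthonormal for $\|\cdot\|_{X'}$. Then (\ref{FLAG}) and Hadamard's inequality give
$$
\Gamma/\Gamma'\ll M^{-2w(R_{t-1}+\dots+R_0)}=M^{-2w\Sigma_t}.
$$
On the other hand, take a basis consisting of monomials in $z,v$ multiplied by $N^{t(D_1-1)}$. For its elements the values $\widetilde P(x)$ are integers of size $O(Z^{tw})$. Hence $\Gamma\ge1$ and $\Gamma'\ll Z^{2twR}$. Comparing the two estimates and using (\ref{HILB}), we get $M\ll Z^{e+1+\varepsilon}$. This is false for large $N$. So (\ref{IND}) holds, and Lemma 3 is proved.

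{\bf Lemma 4.}\,\,{\it Under the conditions of Theorem 1 there is $\sigma>0$ such that
$$
V_i(N,L)\ll \frac{N^k\log N}{L}\qquad\text{for }\ 1\le i\le s,\quad k=2^i,\quad 1\le L\le N^\sigma.
$$}

Proof. In case (A) we have $k=2$. The integers $h_1,h_2$ are nonzero, have opposite signs and are $O(N/L)$. By Lemma 1, the pairs $(h_1,h_2)$ for which $|h_1/h_2|$ is not a $d$-th power contribute $O(N^2/L^2)$. The number of other pairs is $\ll\sum_{p\le N}p\cdot N/(Lp^d)\ll (N/L)\log N$. For each of them $n_1$ determines $n_2$. This settles case (A).

Now consider cases (B) and (C). Put $\kappa=1/(4K)$. Put $T=1$ in case (B) and $T=N^{sK}$ in case (C). In both cases $T\le \min(N^{d-4},N^{d/2})$.

{\it The lattice of relations.} For ${\bf n}\in\mathcal{N}^k$ write ${\bf f}=(f(n_1),\dots,f(n_k))$. Let $S$ be the real span of the integer vectors ${\bf h}$ satisfying (\ref{V1}). Let $\rho=\dim S$, let $\Lambda=S\cap\mathbb{Z}^k$, and let $\Delta\ge1$ be the determinant of $\Lambda$. Tuples with $\rho=0$ contribute nothing, by (\ref{V2}). The lattice $\Lambda$ has $\rho$ independent vectors of length $O(N)$. Hence for every fixed $C$
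\begin{equation}
\#\{{\bf h}\in\Lambda:\ |{\bf h}|\le CN\}\ll N^\rho/\Delta.
\label{LAT}
\end{equation}
Expanding a vector ${\bf y}\in S$ in $\rho$ independent solutions of (\ref{V1}) by Cramer's rule, we get
\begin{equation}
|{\bf y}\cdot{\bf f}|\ll T_iN^{\rho-1}|{\bf y}|/\Delta\qquad({\bf y}\in S).
\label{TOL}
\end{equation}
In case (B) we even have ${\bf y}\cdot{\bf f}=0$ on $S$. As $f(n_j)\asymp N^d$, the space $S$ contains no unit coordinate vector ${\bf e}_j$. In particular $r=k-\rho\ge1$.

Choose a set $I$ of $\rho$ indices for which the corresponding minor of a basis matrix of $\Lambda$ is nonzero. We call the other $r$ indices {\it free}. For $\nu\in I$ let ${\bf y}^{(\nu)}$ be the primitive vector of $\Lambda$ whose $\nu$-th coordinate is positive and whose other coordinates in $I$ are zero. These vectors span $S$. Up to sign and a common factor, their coordinates are $\rho\times\rho$ minors of the basis matrix. The squares of all such minors sum to $\Delta^2$, so the coordinates are at most $\Delta$ in absolute value. By (\ref{TOL}),
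\begin{equation}
|{\bf y}^{(\nu)}\cdot{\bf f}|\le T/N\qquad(\nu\in I).
\label{Y}
\end{equation}
Let $H$ be the power of $2$ with $\Delta\le H<2\Delta$. There are $O(1)$ choices of $I$, so we fix $I$ and sort the tuples ${\bf n}$ according to $H$.

Fix the $n_j$ with free indices, and apply Lemma 3 to the form $\ell$ with coefficients $-\varphi(n_j/N)$. We claim that each $n_\nu$, $\nu\in I$, takes at most $\Omega$ values, where $\Omega\ge1$ and
\begin{equation}
\Omega^\rho\ll N^{\beta\kappa/2}H^{1-\beta}
\label{OM}
\end{equation}
with a constant $\beta\in(0,1)$. In case (B) we use the last assertion of Lemma 3 with $D_1=d$. By (\ref{RHO}) we have $\rho q<d$. So (\ref{OM}) holds if $\varepsilon$ and $\beta$ are small and $D_2$ is large. In case (C) we take $D_1=K^3$ and $D_2=4K^4$. Then $w+sK\le 8K^7\le d$, so (\ref{Y}) implies (\ref{GAP}). By (\ref{RHO}) we may assume $\rho(q+\varepsilon)\le K^3/3$, and (\ref{OM}) holds with $\beta=2/3$.

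Call ${\bf y}^{(\nu)}$ {\it special} if ${\bf y}^{(\nu)}=p^d{\bf e}_\nu-p'^d{\bf e}_j$ with a free index $j$ and positive integers $p,p'$. We distinguish three classes of tuples.

1) $H>N^\kappa$. For given $H$ there are at most $N^r\Omega^\rho$ tuples. By (\ref{LAT}) and (\ref{OM}) they contribute $O(N^{k+\beta\kappa/2}H^{-\beta})$. The sum over $H$ is $O(N^{k-\beta\kappa/2})$.

2) $H\le N^\kappa$ and some ${\bf y}^{(\nu)}$ is not special. There are $O(H^k)=O(N^{1/4})$ choices of this vector. By (\ref{Y}), either it has at least three nonzero coordinates, or it has exactly two and their signs are opposite. In the latter case they are coprime, so the ratio of their absolute values is not a $d$-th power. By Lemma 2 or Lemma 1 respectively, there are $O(N^{r-1/3})$ choices of $n_\nu$ and the free $n_j$ together. So the contribution of a given $H$ is
$$
\ll N^{1/4}\,N^{r-1/3}\,\Omega^{\rho}\,\frac{N^\rho}H\ll N^{k-1/12+\kappa/2}H^{-\beta}.
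$$
As $\kappa\le1/16$, the sum over $H$ is $O(N^{k-1/20})$.

3) $H\le N^\kappa$ and all the ${\bf y}^{(\nu)}$ are special. There are $O(H^{2\rho/d})=O(H^{3/4})$ choices of these vectors. By (\ref{Y}), once they are chosen the free $n_j$ determine ${\bf n}$. So there are $O(N^rH^{3/4})$ tuples. Fix one of them. Let ${\bf h}'$ denote ${\bf h}$ with its last $k/2$ coordinates replaced by zeros, and put $\xi({\bf h})={\bf h}'\cdot{\bf f}$. This is the sum in (\ref{V2}).

Suppose first that each ${\bf y}^{(\nu)}$ is supported in one of the two halves of $\{1,\dots,k\}$. Then ${\bf h}'\in S$ for every ${\bf h}\in S$. For a solution of (\ref{V1}) we get $\xi({\bf h})=0$ in case (B). In case (C) we get $|\xi({\bf h})|\ll T_iN^{k-1}\le T_{i-1}/N$ by (\ref{TOL}). So (\ref{V2}) cannot hold.

Otherwise some ${\bf y}={\bf y}^{(\nu)}$ has one nonzero coordinate in each half. By (\ref{Y}) these coordinates are of comparable size, so $|\xi({\bf y})|\gg N^d|{\bf y}|$. Let $L\le N^{1/2}$. Since $|{\bf y}|\ll N^\kappa$, there is an integer multiple ${\bf y}^*$ of ${\bf y}$ with
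$$
|{\bf y}^*|\ll N/L,\qquad |\xi({\bf y}^*)|>2N^{d+1}/L.
$$
Let ${\bf h}$ run through the solutions of (\ref{V1}), (\ref{V2}), and let $j$ run through the integers of $[0,L)$. The vectors ${\bf h}+j{\bf y}^*$ are all distinct, belong to $\Lambda$ and have length $O(N)$. By (\ref{LAT}) there are $O(N^\rho/(HL))$ solutions. So the third class contributes
$$
\ll \frac{N^k}L\sum_HH^{-1/4}\ll\frac{N^k}L.
$$
Lemma 4 follows, with $\sigma=\min(\beta\kappa/2,1/20)$.

{\bf Remark.}\,\, Some restriction on $s$ is needed here. There are $\gg N^kL^{-k/2}$ half-tuples with positive $h_j\ll N/L$ which satisfy (\ref{V2}). By the Cauchy--Schwarz inequality, $V_i(N,L)\gg N^{2k-d-1}L^{1-k}$. So the bound of Lemma 4 is false when $2^i>d+1$.

{\bf Lemma 5.}\,\,{\it Let $m>m_0$. Suppose that
\begin{equation}
\mu(B_j)\ge\left(1-\frac1{50j^\theta}\right)\mu(B_{j-1})
\label{HYP}
\end{equation}
for all $j$ with $m_0<j<m$. Then (\ref{HYP}) holds for $j=m$.}

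Proof. Here the implied constants may depend on $J$. Define
$$
b_i=\exp(m^{i\theta}/6)\qquad(0\le i\le s),
$$
$$
p_i=\lceil m^{i\theta}\rceil,\qquad C_i=B_{m-p_i},\qquad \lambda_i=2^{l_{m-p_i}}\qquad(1\le i\le s),
$$
and put $C_{s+1}=J$. As $s\theta<1$, we have $p_i\le\sigma m$ and $p_i\le m/2$. The set $C_i$ is a union of intervals of length $1/\lambda_i$, and $B_{m-1}\subset C_1\subset\dots\subset C_{s+1}$.

We have $(1-x)^{-1}\le \exp(2x)$ for $0\le x\le1/2$. Also,
$$
\sum_{m-p_{i+1}<j<m}j^{-\theta}\le4m^{i\theta}\quad(0\le i<s),\qquad \sum_{1\le j<m}j^{-\theta}\le2m^{s\theta}.
$$
So (\ref{HYP}) gives
\begin{equation}
\mu(C_{i+1})\le b_i\,\mu(B_{m-1})\qquad(0\le i\le s).
\label{LOSS}
\end{equation}
By (\ref{PARA}) we have $\lambda_i\le N^{d+1}2^{-p_i}$. By Lemma 4, with $k=2^i$,
\begin{equation}
N^{-k}V_i(N,2^{p_i})\ll m\,2^{-m^{i\theta}}\ll b_i^{-3}\qquad(1\le i\le s).
\label{EN}
\end{equation}

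Write ${\rm e}(x)=\exp(2\pi\sqrt{-1}\,x)$. Convolution with $\chi_\lambda$ multiplies ${\rm e}(\xi x)$ by $\widehat\chi(\xi/\lambda)$. The function $\Phi$ is a sum of $N$ periodic indicator functions. Each has mean $2c_1\delta_m/N$, and its other Fourier coefficients are no larger in absolute value. Hence
\begin{equation}
\Phi*\chi_{\lambda_1}=2c_1\delta_m\left(\widehat\chi(0)+G_1\right),
\label{G1}
\end{equation}
where $G_1$ collects the frequencies $hf(n)$ with $h\ne0$. For $1\le i<s$ we write inductively
\begin{equation}
G_i^2*\chi_{\lambda_{i+1}}=F_i+G_{i+1},
\label{GI}
\end{equation}
where $F_i$ collects the frequencies of absolute value at most $T_i$, and $G_{i+1}$ collects the others. All these functions are real. By induction, with $k=2^i$,
$$
G_i(x)=N^{-k/2}\sum_{{\bf n},{\bf h}}u_{{\bf n},{\bf h}}\,{\rm e}\Big(x\sum_{j=1}^{k/2}h_jf(n_j)\Big),\qquad u_{{\bf n},{\bf h}}=O(1).
$$
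The sum is over the half-tuples with $n_j\in\mathcal{N}$ and $|h_j|\le N$ which satisfy (\ref{V2}) with $L=2^{p_i}$. For $i=1$ this holds because $T_0<f(n)$ and $\lambda_1\le Nf(n)$. The shifts $\eta_n$ enter only through the coefficients.

Thus the terms of $G_i^2$ with frequency at most $T_i$ in absolute value are counted by $V_i(N,2^{p_i})$. So (\ref{EN}) gives
\begin{equation}
\sup|F_i|\ll b_i^{-3}\quad(1\le i<s),\qquad \int_JG_s^2\ll b_s^{-3}.
\label{LOW}
\end{equation}
For the second bound we majorize ${\bf 1}_J(x)$ by $\chi((x-x_0)/2)$ with $x_0\in J$. The Fourier transform of this majorant is supported in $[-1/2,1/2]\subset[-T_s,T_s]$.

Now put
$$
Q_i=\frac1{\mu(B_{m-1})}\int_{C_i}G_i^2.
$$
From (\ref{LOSS}) and (\ref{LOW}) we get $Q_s\ll b_s^{-2}$. For $i<s$ we use (\ref{SMOOTH}) and (\ref{GI}):
$$
\int_{C_i}G_i^2\le\int_{C_{i+1}}G_i^2\le\int_{C_{i+1}}(F_i+G_{i+1}).
$$
By (\ref{LOSS}), (\ref{LOW}) and the Cauchy--Schwarz inequality,
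$$
Q_i\ll b_i^{-2}+(b_iQ_{i+1})^{1/2}.
$$
Since $b_{i+1}\ge b_i^3$, descending induction gives $Q_i\ll b_i^{-2}$ for all $i$. In particular $Q_1\le1$, as $m_0$ is large.

Finally, from (\ref{SMOOTH}), (\ref{G1}) and (\ref{LOSS}) with $i=0$ we obtain
$$
\mu(A_m\cap B_{m-1})\le\int_{C_1}\Phi*\chi_{\lambda_1}\le2c_1\delta_m\left(\widehat\chi(0)b_0+(b_0Q_1)^{1/2}\right)\mu(B_{m-1}).
$$
As $b_0<2$, the choice of $c$ in (\ref{PARA}) shows that this is at most $\mu(B_{m-1})/(100m^\theta)$. The same bound holds for $\mu(A'_m)$. Indeed, by (\ref{APRIME}) this measure is exponentially small in $m$, whereas $\mu(B_{m-1})\ge\mu(J)\exp(-m^{1-\theta}/6)$ by (\ref{LOSS}). Now (\ref{STEP}) gives (\ref{HYP}) for $j=m$. Lemma 5 is proved.

\vskip+0.5cm
{\bf 5.\,\, Proof of Theorem 1.}

It is enough to consider a closed dyadic interval $J$ of length at most $1$. Suppose that the intersection of $J$ with the set (\ref{SET}) has Hausdorff dimension less than some $\gamma<1$. Choose $m_0$ as in Section 3. This choice does not depend on $\mathcal{U}$. The intersection has zero $\gamma$-dimensional Hausdorff measure, so it can be covered by a family $\mathcal{U}$ satisfying (\ref{U}).

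Construct the sets $B_m$ for this family. By Lemma 5 and induction, all of them have positive measure. They are compact and nested, so they have a common point $\alpha\in J$. This point lies outside $E_m$ for every $m>m_0$. Hence for $2^m\le n<2^{m+1}$ and $m>m_0$
$$
\|\alpha f(n)-\eta_n\|\ge\frac{c}{2^m\,m^\theta}\ge\frac{c}{n(\log_2n)^\theta},
$$
and $\alpha$ belongs to the set (\ref{SET}). But each $U\in\mathcal{U}$ is disjoint from some $B_m$, so $\alpha$ is not covered by $\mathcal{U}$. This contradiction proves Theorem 1.

\end{document}
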